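\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\K}{{\cal K}}
\newcommand{\X}{{\cal X}}
\newcommand{\Hy}{{\cal H}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sgn}{\operatorname{sgn}}
\begin{document}

\title{\bf Global solutions and relaxation to the vacuum for the Dirac-Klein-Gordon system with a filled Dirac sea in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the Dirac-Klein-Gordon system in two space dimensions for a massless spinor field whose negative energy states are occupied, with no ultraviolet cutoff. After mass renormalization the system is globally well-posed in the energy space. Every solution whose data agree with the vacuum outside a disc returns to the vacuum: the scalar field tends to zero in $L^2$ and the density matrix tends weakly to the free Dirac sea. No smallness or symmetry is assumed. The proof writes the renormalized energy as a sum of squares, derives a Morawetz estimate from a quantum energy inequality on hyperboloids, and uses the damping caused by pair creation.
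\end{abstract}

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{\hspace{-1.8em}{\it 2020 Mathematics Subject Classification:} 35Q41, 35L70, 35B40, 81T16}

\section{Introduction and main results}
We study on $\R^{1+2}$ the system
\begin{eqnarray}
\label{D} i\partial_t\gamma & = & [D+\phi\beta,\gamma] \\
\label{KG} (\partial_t^2-\Delta+m^2)\phi & = & -\rho
\end{eqnarray}
with data of arbitrary size
\begin{equation}\label{data}
\gamma(0)=\gamma^{\rm in}\,,\quad \phi(0)=\phi_0\,,\quad \partial_t\phi(0)=\phi_1\,.
\end{equation}
The field $\phi$ is real, $m>0$, and $D=-i\alpha\cdot\nabla$, where $\alpha^1,\alpha^2,\beta$ are the Pauli matrices. The operator $\gamma(t)$ on $L^2(\R^2,{\bf C}^2)$ is a {\it state}, which means $0\le\gamma\le1$. We put
$$\Omega=|D|\,,\quad V=\phi\beta\,,\quad H=D+V\,,\quad \gamma_0=\tfrac12(1-D\Omega^{-1})\,,\quad Q=\gamma-\gamma_0\,.$$
The pair $(\gamma,\phi)=(\gamma_0,0)$ is the vacuum. The source $\rho$ is the renormalized scalar density,
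\begin{equation}\label{Z}
\rho(t,x)=\re\tr\beta Z(t;x,x)\,,\qquad Z=Q+\tfrac12V\Omega^{-1}\,.
\end{equation}
The term $\frac12V\Omega^{-1}$ is the usual mass counterterm: formally it adds $\phi\,(2\pi)^{-2}\int|p|^{-1}dp$ to the density of $Q$. A coupling constant in front of $\rho$ can be scaled into $m$, so all couplings are covered.

If one takes instead $\gamma=|\psi\rangle\langle\psi|$ and $\rho=\langle\beta\psi,\psi\rangle$, one obtains the classical Dirac-Klein-Gordon system. Its energy is unbounded below. Large solutions were constructed globally by Chadam \cite{C} in one dimension and by Gr\"unrock and Pecher \cite{GP} in two, following the local theory of d'Ancona, Foschi and Selberg \cite{AFS}. These proofs rest on charge conservation and allow the scalar field to grow. Decay and scattering in two dimensions were obtained for small data by Dong and Wyatt \cite{DW}, Dong, Li, Ma and Yuan \cite{DLMY}, and Bejenaru and Borges \cite{BB}.

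Dirac's remedy for the negative energies is to fill them. The resulting mean field theory goes back to Chaix and Iracane \cite{CI}. With an ultraviolet cutoff, global solutions were found by Hainzl, Lewin and Sparber \cite{HLS} and by Borrelli and Morellini \cite{BM} for instantaneous interactions, and by Sabin \cite{S} for a coupling to a wave or Klein-Gordon equation. Sabin's work is the closest to ours. Renormalized equations without cutoff have been studied for spatially homogeneous fields \cite{BHP}, in perturbation theory \cite{JMS} and in the linear approximation \cite{MP}. For nonrelativistic fermions, return to a Fermi sea was proved for small perturbations by Lewin and Sabin \cite{LS}; see \cite{BHS} for later developments.

In this paper we work without cutoff and determine the limit of large solutions as $t\to\infty$. We know of no earlier large data result of this kind for a relativistic fermion field coupled to a boson field in two or more dimensions. The proof has three parts.

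First, with $N=(\gamma-\gamma^2)^{1/2}$, the formal renormalized energy $\Tr(H\gamma-D\gamma_0)+\frac14\Tr(V\Omega^{-1}V)$ of the fermions is a sum of two squares,
\begin{equation}\label{EF}
E_F=\|Z\Omega^{1/2}\|_{HS}^2+\|N\Omega^{1/2}\|_{HS}^2\,.
\end{equation}
For $\phi=0$ this is the positivity found by Bach, Barbaroux, Helffer and Siedentop \cite{BBHS}. The density is not defined at a fixed time on the energy space, but it is square integrable in space and time. A Hilbert-Schmidt estimate of this type was used for the Schr\"odinger equation by Chen, Hong and Pavlovi\'c \cite{CHP}.

Second, the same square can be completed on a hyperboloid, up to an error proportional to the hyperbolic area of the support. This is a quantum energy inequality in the spirit of Fewster and Verch \cite{FV}, but its dependence on $\phi$ is explicit and no smallness is needed. Together with the scale invariance of (\ref{D}) it gives a monotone quantity and a bound for $\iint\phi^4/t$. This is the analogue of Nakanishi's Morawetz estimate \cite{N} for the defocusing Klein-Gordon equation.

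Third, where $\phi$ is small in $L^4$, it is damped by the creation of massless pairs. Monotonicity then carries this smallness to all later times.

\medskip
We now fix the function spaces. $\Tr$ is the operator trace, $\tr$ the matrix trace, and $\|\cdot\|_{HS}$ the Hilbert-Schmidt norm. Let $\K$ be the Hilbert space of operators $A:\dot H^{-1/2}\to L^2$ with
$$\|A\|_{\K}=\|A\Omega^{1/2}\|_{HS}<\infty\,.$$
The free flow $A\mapsto e^{-itD}Ae^{itD}$ is unitary on $\K$. For the scalar field we use the Bessel potential space $Y=H^{9/16,4}(\R^2)\subset L^\infty\cap L^4$ and
$$\X(I)=H^1(I\times\R^2)\cap L^2(I,Y)\,.$$
For $\phi\in\X(I)$, equation (\ref{D}) means $\gamma(t)=U(t,0)\gamma(0)U(t,0)^*$, where $U$ is the unitary propagator of $H(t)$. Let $\chi$ be an even real Schwartz function with $\chi(0)=1$, and $\chi_n=\chi(\Omega/n)$. The precise meaning of (\ref{Z}) is
\begin{equation}\label{rho}
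\rho=\rho[Z]:=\lim_{n\to\infty}\re\tr\beta(\chi_nZ\chi_n)(x,x)\quad\mbox{in }{\cal D}'(I\times\R^2)\,.
\end{equation}
We will see that the limit exists and does not depend on $\chi$. The data have {\it finite energy} if $\phi_0\in H^1$, $\phi_1\in L^2$ and $Z(0),N(0)\in\K$. The energy is
$$E=\frac12\int(\phi_t^2+|\nabla\phi|^2+m^2\phi^2)\,dx+E_F\,.$$
A state {\it is the vacuum outside} a set $B$ if $1_{B^c}Q1_{B^c}=0$.

The following is a special case of the Strichartz estimates for the wave equation \cite{GV}, with the mass term treated as a source.
\begin{prop}\label{Str}
If $(\partial_t^2-\Delta+m^2)\phi=f$ on $I=[0,T]$, $T\le1$, then
$$\|\phi\|_{L^\infty H^1}+\|\phi_t\|_{L^\infty L^2}+\|\phi\|_{L^8H^{5/8,4}}\le C(\|\phi_0\|_{H^1}+\|\phi_1\|_{L^2}+\|f\|_{L^1L^2})\,.$$
\end{prop}

Our first theorem provides the dynamics.
\begin{theorem}\label{T1}
For all data of finite energy the problem (\ref{D}), (\ref{KG}), (\ref{data}) has a unique global solution with
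$$\phi\in C^0(\R,H^1)\cap C^1(\R,L^2)\cap L^2_{loc}(\R,Y)\,,\qquad Z,N\in C^0(\R,\K)\,.$$
The energy is conserved. On bounded time intervals $(\phi,\phi_t,Z,N)$ depends locally Lipschitz continuously on its initial value in $H^1\times L^2\times\K\times\K$.
\end{theorem}
The main result is the second theorem.
\begin{theorem}\label{T2}
Let the data have finite energy $E$. Assume that $\phi_0,\phi_1$ vanish and $\gamma^{\rm in}$ is the vacuum outside the disc $\{|x|\le R\}$. Then for $t\ge2$
\begin{equation}\label{decay}
\int\Big(\phi^2+\Big(1-\frac{|x|}t\Big)_+(\phi_t^2+|\nabla\phi|^2)\Big)dx\le\frac{C(m,R,E)}{(\log t)^{1/240}}\,,
\end{equation}
and $\gamma(t)\to\gamma_0$ in the weak operator topology as $t\to\infty$.
\end{theorem}
By the energy bound, $\phi(t)\to0$ in $L^p$ for all $2\le p<\infty$. In particular no soliton or breather can form from such data, whether at rest or moving.

One may take $\phi_0=0$, any compactly supported $\phi_1\in L^2$, and
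$$\gamma^{\rm in}=(1-\Pi)\gamma_0(1-\Pi)+\Pi\,,$$
where $\Pi$ is the orthogonal projection onto a finite dimensional subspace of $C_0^\infty$. By Proposition \ref{lin}, any compactly supported $\phi_0\in H^1$ is reached from these data by switching on the field.

We state the limits of the result. The spinor is massless, and Theorem \ref{T2} needs localized data. The rate is surely not optimal, and we do not prove that $\gamma$ scatters. Nothing is claimed about the classical system without the sea.

\section{Proof of the Theorems}
Since $\gamma=Z+\frac12(1-H\Omega^{-1})$, equation (\ref{D}) gives
\begin{equation}\label{Zeq}
i\partial_tZ=[D,Z]+[V,Z]+P_1+P_2\,,\qquad i\partial_tN=[D,N]+[V,N]\,,
\end{equation}
where
$$P_1=\tfrac i2V_t\Omega^{-1}+\tfrac12D[\Omega^{-1},V]\,,\qquad P_2=\tfrac12V[\Omega^{-1},V]\,.$$
For $\re\lambda>0$ and $k\in\R^2$ put $\mu=(\lambda^2+|k|^2)^{1/2}$, with $\re\mu>0$. Let ${\cal B}$ be the causal operator on functions of $(t,x)\in\R^+\times\R^2$ whose Laplace-Fourier symbol is $\mu-\lambda$. We have $|\mu-\lambda|\le|k|$, because $|\mu-\lambda|\le|\mu+\lambda|$ and the product of these two numbers is $|k|^2$.

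The next two propositions concern (\ref{D}) with a given field $\phi$. They are proved in Section 3, and they also hold backward in time.
\begin{prop}\label{lin}
Let $I=[0,T]$, $\phi\in\X(I)$ and $Z(0),N(0)\in\K$. Then $Z,N\in C^0(I,\K)$. The limit (\ref{rho}) exists, is independent of $\chi$, and satisfies
\begin{equation}\label{split}
\rho=\tfrac18(\phi_t+{\cal B}\phi)+\rho'\,,
\end{equation}
$$\|\rho'\|_{L^2(I\times\R^2)}\le C\|Z(0)\|_{\K}+C\int_I\|\phi\|_Y(\|Z\|_{\K}+\|\phi\|_{H^1})\,dt\,,$$
with $C$ independent of $T$. The map $(\phi,Z(0),N(0))\mapsto(Z,N,\rho)$ from $\X(I)\times\K^2$ to $C^0(I,\K)^2\times L^2(I\times\R^2)$ is Lipschitz on bounded sets, uniformly for $T\le1$.
\end{prop}
\begin{prop}\label{en}
Under the same assumptions $E_F(t)-E_F(0)=\int_0^t\!\int\phi_t\rho\,dx\,dt'$.
\end{prop}

We may choose $\chi_n$ to be a convolution with a kernel supported in $|x|\le1/n$. Finite speed of propagation for the Dirac equation then gives two {\it causality properties}.
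\begin{itemize}
\item[(a)] If an open set contains the backward light cone of each of its points, then $\rho$ on this set depends only on $\gamma(0)$ and on the values of $\phi$ in the set.
\item[(b)] Suppose that $\gamma(0)$ is the vacuum outside $\{|x|\le R\}$ and $\phi=0$ for $|x|>R+t$. Then $\gamma(t)$ is the vacuum outside $\{|x|\le R+t\}$, and $\rho=0$ there.
\end{itemize}

\noindent{\bf Proof} of Theorem \ref{T1}. Consider the fields on $[0,\delta]$ with $\phi(0)=\phi_0$, normed by the left hand side in Proposition \ref{Str}. This norm controls the norm of $\X$. Map $\phi$ to the solution of (\ref{KG}) with data $(\phi_0,\phi_1)$, where $\rho$ is computed from $\phi$ by Proposition \ref{lin}. Since $\|\rho\|_{L^1L^2}\le\delta^{1/2}\|\rho\|_{L^2L^2}$, this map is a contraction on a ball for some $\delta=\delta(m,E)$. The same estimates give uniqueness and Lipschitz dependence.

By Proposition \ref{en} and the energy identity for (\ref{KG}), $E$ is conserved. All its terms are nonnegative, so the local step can be repeated with the same $\delta$. \hfill$\Box$

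\medskip
The proof also shows that, on every interval $I$ of length one,
\begin{equation}\label{unit}
\|\rho\|_{L^2(I\times\R^2)}+\|\phi\|_{L^8(I,H^{5/8,4})}\le C(m,E)\,.
\end{equation}
For the data of Theorem \ref{T2}, the iteration preserves the property that $\phi=0$ for $|x|>R+t$, by (b). So the solution has this property.

The next lemma expresses the damping by pair creation.
\begin{lemma}\label{damp}
For a solution of energy $E$ and an interval $I$ of length $\ell\ge1$,
$$\frac1\ell\int_I\|\phi\|_{L^2}^2dt\le C(m,E)\Big(\frac1\ell+\ell\Big(\frac1\ell\int_I\|\phi\|_{L^4}^4dt\Big)^{1/20}\Big)\,.$$
\end{lemma}
{\bf Proof:} Let $I=[0,\ell]$. Insert (\ref{split}) into (\ref{KG}) and extend $\rho'$ by zero to $t>\ell$. The resulting linear equation is causal, so its solution equals $\phi$ on $I$. The Laplace-Fourier transform of this solution is
$$\frac{-\widetilde{\rho'}+\widehat\phi_1+(\lambda+\frac18)\widehat\phi_0}{\mu^2+\frac18\mu+m^2}\,.$$
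Both roots of the denominator have negative real part. Hence its modulus is at least $c(1+|\mu|^2)$ for $\re\mu\ge0$. Moreover $|\lambda|^2\le|\mu|^2+|k|^2$, and $|\mu|^2\ge|\omega^2-|k|^2|$ with $\omega=\operatorname{Im}\lambda$. Finally, $\int(1+|\omega^2-|k|^2|)^{-1}d\omega\le C$. The Paley-Wiener theorem gives
$$\|\phi\|_{L^2(I\times\R^2)}\le C(\|\rho'\|_{L^2}+\|\phi_0\|_{H^1}+\|\phi_1\|_{L^2})\le C+C\int_I\|\phi\|_Ydt\,.$$
Now use $\|\phi\|_Y\le C\|\phi\|_{L^4}^{1/10}\|\phi\|_{H^{5/8,4}}^{9/10}$, H\"older's inequality and (\ref{unit}). \hfill$\Box$

\medskip
To state the key inequalities, let $S=t\partial_t+x\cdot\nabla$. For $L\ge1$ and $\tau>0$ put
$$ {\cal C}=\{|x|<t-L\}\,,\quad \Hy_\tau=\{t=\sqrt{\tau^2+|x|^2}\}\,,\quad {\cal G}_\tau=\{t<\sqrt{\tau^2+|x|^2}\}\,.$$
The set ${\cal C}\cap{\cal G}_\tau$ is bounded. The hyperboloid $\Hy_\tau$ carries its induced metric, with area element $dA$. Inside the light cone $dx\,dt=dA\,d\tau$.
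\begin{prop}\label{work}
Let $R_*\ge2$ and $t_*=L+R_*$. Let $\phi$ belong to $\X([t_*,t'])$ for all $t'$, vanish for $t$ near and below $t_*$, and have its support in ${\cal C}$. Let $\gamma$ solve (\ref{D}). Assume that $\gamma(t_*)$ is the vacuum outside $\{|x|\le R_*-1\}$ and that $E_*=E_F(t_*)<\infty$. Then for $\tau,T\ge t_*$
\begin{eqnarray}
\label{W1}\int_{{\cal G}_\tau}\phi_t\,\rho&\ge&-E_*\,,\\
\label{W2}\int_{{\cal G}_\tau}(S\phi+\phi)\rho&\ge&-C_*L-C\Big(\frac\tau L+\|\phi\|_{L^2(\Hy_\tau)}^2\Big)\,,\\
\label{W3}\int_{t<T}(S\phi+\phi)\rho+\Theta_w&\ge&-C_*L-C\,\frac TL\,\big(1+\|\phi(T)\|_{L^2}^2\big)\,.
\end{eqnarray}
Here $C$ is an absolute constant and $C_*$ depends only on $R_*$ and $E_*$. Furthermore
$$\Theta_w=\Tr\big((w^*Gw-G)\gamma(T)\big)\,,\qquad G=TH(T)+\tfrac i2(x\cdot\nabla+\nabla\cdot x)\,,$$
where $w=e^{ih}$ and $h$ is any self-adjoint finite rank operator with range in $C_0^\infty(\{|x|<T-L\})$.
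\end{prop}
This is proved in Section 4. The term $\Theta_w$ is only needed for the convergence of $\gamma$.

\medskip
\noindent{\bf Proof} of Theorem \ref{T2}. Constants may depend on $m,R,E$. Let $T$ be large and put $L=T^{1/2}$, $R_*=R+2$ and $t_0=t_*+1$. Translate time so that the data are given at $t_0$. We estimate the solution at time $T$, which is the original time $T-t_0$. All large original times arise in this way.

Extend $\phi$ to $[t_*,t_0]$ by the free Klein-Gordon wave with the same data, multiplied by a cutoff in $t$ that vanishes near $t_*$. Solve (\ref{D}) backward in this field. By Proposition \ref{lin} and (b), the hypotheses of Proposition \ref{work} hold with $E_*\le C$. The layer $t_*<t<t_0$ contributes $O(1)$ to the integral in (\ref{W1}), and $O(L)$ to those in (\ref{W2}) and (\ref{W3}). From now on all space-time integrals are over $t>t_0$. Note that $t\le t_0+C$ on ${\cal C}\cap{\cal G}_{t_0}$.

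\smallskip\noindent
{\bf Step 1: the energy flux.} Let $\tau\ge t_0$. On $\Hy_\tau$ write $t=\tau\cosh\eta$. Denote by $\phi_n,\phi_r,\phi_\vartheta$ the derivatives along the future normal, the radial and the angular unit vectors. The energy identity for (\ref{KG}) on ${\cal G}_\tau$, together with (\ref{W1}), gives
\begin{equation}\label{flux}
\int_{\Hy_\tau}\Big(e^\eta(\phi_n-\phi_r)^2+\cosh\eta\,(\phi_\vartheta^2+m^2\phi^2)\Big)dA\le C\,.
\end{equation}
This and the following integral identities for $\phi$ are justified by mollification, since $\rho\in L^2_{loc}$.

\smallskip\noindent
{\bf Step 2: a monotone quantity.} Put
$$q=\phi_t^2-|\nabla\phi|^2=\phi_n^2-\phi_r^2-\phi_\vartheta^2\,,\qquad {\cal L}=\tfrac12(q+m^2\phi^2)\,.$$
With $(X^\nu)=(t,x)$ and $(\partial^\nu)=(\partial_t,-\nabla)$, the current
$$j^\nu=(S\phi+\phi)\partial^\nu\phi-\tfrac12X^\nu(q-m^2\phi^2)$$
satisfies
\begin{equation}\label{div}
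\partial_\nu j^\nu=-(S\phi+\phi)\rho+{\cal L}\,.
\end{equation}
Its flux through $t=t_0$ is $O(L)$. Its flux through $\Hy_\tau$ is $\tau e(\tau)+\int_{\Hy_\tau}\phi\phi_n\,dA$, where
$$e(\tau)=\frac12\int_{\Hy_\tau}(\phi_n^2+m^2\phi^2)\,dA+\frac12g(\tau)\,,\qquad g(\tau)=\int_{\Hy_\tau}(\phi_r^2+\phi_\vartheta^2)\,dA\,.$$
Let ${\cal S}(\tau)=\int_{{\cal G}_\tau}{\cal L}$, so that ${\cal S}'=e-g$. For $\tau\le T$ we have $\tau/L\le L$. Therefore (\ref{div}), (\ref{W2}) and (\ref{flux}) give a constant $C_1$ such that
$$e(\tau)\le F(\tau):=\frac{{\cal S}(\tau)+C_1L}{\tau-1}\qquad(t_0\le\tau\le T)\,.$$
Consequently
\begin{equation}\label{mono}
F'=\frac{e-g-F}{\tau-1}\le-\frac g{\tau-1}\,.
\end{equation}
Since $F(t_0)\le C$, we obtain $e\le F\le C$ and $\int_{t_0}^Tg\,d\tau/\tau\le C$.

The isoperimetric inequality on $\Hy_\tau$ gives $\|f\|_{L^2}\le C\|\nabla f\|_{L^1}$, with $C$ independent of $\tau$. For $f=\phi^2$ it yields $\|\phi\|_{L^4(\Hy_\tau)}^4\le Cg(\tau)$. As $\tau\le t$, we arrive at the Morawetz estimate
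\begin{equation}\label{Mor}
\int_{t_0}^T\|\phi(t)\|_{L^4}^4\frac{dt}t\le C\,.
\end{equation}

\smallskip\noindent
{\bf Step 3: $F$ becomes small.} The integral of $T_1^{-1}\int_{t_0}^{T_1}\|\phi\|_{L^4}^4dt$ with respect to $dT_1/T_1$ over $[t_0,T]$ is bounded by (\ref{Mor}). So for some $T_1\in[T^{2/3},T^{3/4}]$ this average is at most $C/\log T$. Divide $[t_0,T_1]$ into equal intervals of length comparable to $(\log T)^{1/40}$. Lemma \ref{damp} and Jensen's inequality give
\begin{equation}\label{L2}
\int_{t_0}^{T_1}\|\phi\|_{L^2}^2dt\le CT_1(\log T)^{-1/40}\,.
\end{equation}
Put $K=(\log T)^{1/120}$ and $\tau_1=T_1/K$, and split ${\cal S}(\tau_1)$ at $t=T_1$.

For $t<T_1$ we use ${\cal L}=\frac12\partial_\nu(\phi\,\partial^\nu\phi)+\frac12\phi\rho+m^2\phi^2$. The boundary terms are bounded in terms of $E$ and $e(\tau_1)$. By (\ref{unit}) and (\ref{L2}), this part is at most $C+CT_1(\log T)^{-1/80}$.

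For $t>T_1$ we have $\cosh\eta\ge K$. We use $2{\cal L}\le(\phi_n-\phi_r)(\phi_n+\phi_r)+m^2\phi^2$. By (\ref{flux}) and $e\le C$, each hyperboloid contributes at most $CK^{-1/2}$. So this part is at most $C\tau_1K^{-1/2}$.

Put $\delta=(\log T)^{-1/240}$. We have shown $F(\tau_1)\le C\delta$. By (\ref{mono}), $e(\tau)\le C\delta$ for $\tau_1\le\tau\le T$.

\smallskip\noindent
{\bf Step 4: return to a flat time slice.} Since $\int_{\Hy_\tau}|{\cal L}|\,dA\le e(\tau)$ and $\tau_1\le T^{3/4}$, we have $\int_{t<T}|{\cal L}|\le C\delta T$. Integrate (\ref{div}) over $t_0<t<T$ and use (\ref{W3}). This gives
\begin{equation}\label{final}
\int j^0(T,x)\,dx-\Theta_w\le C\delta T\,.
\end{equation}
Moreover
$$j^0(T,x)\ge\tfrac12(T-|x|)(\phi_t^2+|\nabla\phi|^2)+\tfrac12Tm^2\phi^2-|\phi\phi_t|\,.$$
Taking $w=1$ proves (\ref{decay}).

\smallskip\noindent
{\bf Step 5: convergence of the state.} Let $\gamma_\infty$ be a weak limit point of $\gamma(t)$ as $t\to\infty$. Since $Z$ is bounded in $\K$ and $\phi(t)\to0$ in $L^2$, we have $Q_\infty=\gamma_\infty-\gamma_0\in\K$.

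Fix $u\in C_0^\infty$ and take $h=\theta|u\rangle\langle u|$ with $\theta\in\R$. By (\ref{final}), $\Theta_w\ge-C\delta T$. Divide by $T$ and pass to the limit:
$$\Tr\big((w^*Dw-D)\gamma_\infty\big)\ge0\,.$$
Differentiation at $\theta=0$ gives $\langle u,\gamma_\infty Du\rangle=\langle Du,\gamma_\infty u\rangle$. Hence $\gamma_\infty$ and $Q_\infty$ commute with $e^{itD}$. The kernel of $Q_\infty$ in Fourier space is a locally integrable function, and it is now supported in the null set $\{|p|=|q|\}$. Thus $Q_\infty=0$. \hfill$\Box$

\section{The estimates for the density}
This section contains the proofs of Propositions \ref{lin} and \ref{en}. Let $\Pi_\pm(p)=\frac12(1\pm\alpha\cdot p/|p|)$. We represent operators by their kernels in Fourier space, with variables $p,q$ and $k=p-q$. We split the kernels into blocks according to two signs $s_1,s_2$. Put
$$\omega=s_1|p|-s_2|q|\,,\qquad \kappa=s_1(|q|-|p|)\,,\qquad M=\Pi_{s_1}(p)\beta\Pi_{s_2}(q)\,.$$
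The free flow multiplies a block by $e^{-it\omega}$. The blocks of $P_1$ are
\begin{equation}\label{P1}
\frac1{8\pi^2}\,\frac M{|q|}\big(i\widehat\phi_t(t,k)+\kappa\,\widehat\phi(t,k)\big)\,,\qquad|\kappa|\le|k|\,.
\end{equation}
The null structure of the system enters through
$$\tr\beta M=\tr M^*M=\frac12\Big(1-s_1s_2\frac{p\cdot q}{|p||q|}\Big)=:|M|^2\,.$$

\begin{lemma}\label{change}
Fix $k\ne0$ and write $q=r\theta$ with $\theta\in S^1$, $r\in\R$, $\sgn r=s_2$. Up to null sets, $(s_1,s_2,q)\mapsto(\omega,\theta)$ is a bijection onto $\R\times S^1$, and
$$r=\frac{|k|^2-\omega^2}{2(\omega-k\cdot\theta)}\,,\qquad |M|^2\frac{dq}{|q|}=\frac12\,d\omega\,d\theta\,.$$
Moreover $\kappa=-\omega$ for $|\omega|<|k|$, and $\kappa=-\omega-2r$ for $|\omega|>|k|$.
\end{lemma}
{\bf Proof:} We have $dq=|r|\,dr\,d\theta$ and $\omega=s_1|k+r\theta|-r$, hence $\partial_r\omega=-2|M|^2$. As $r$ runs through $\R$, $\omega$ runs through $(k\cdot\theta,\infty)$ if $s_1=1$, and through $(-\infty,k\cdot\theta)$ if $s_1=-1$. Squaring $\omega+r=s_1|p|$ gives the formula for $r$. Finally, $s_1=s_2$ corresponds to $|\omega|<|k|$, and $s_1=-s_2$ to $|\omega|>|k|$. \hfill$\Box$

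\begin{lemma}\label{smooth}
Let $P(t)$ have the blocks $c(s_1,s_2,p,q)\widehat f(t,k)M/|q|$ with $|c|\le1$. Then
$$\Big\|\int e^{itD}P(t)e^{-itD}dt\Big\|_{\K}\le C\|f\|_{L^2(\R^{1+2})}\,.$$
For $A\in\K$ we have $\|\rho[e^{-itD}Ae^{itD}]\|_{L^2(\R^{1+2})}\le C\|A\|_{\K}$, where the limit (\ref{rho}) exists in $L^2$.
\end{lemma}
{\bf Proof:} Let $\widetilde f$ be the space-time Fourier transform. The square of the first norm is at most
$$\sum_{s_1,s_2}\iint|\widetilde f(\omega,k)|^2|M|^2\frac{dq}{|q|}\,dk=\pi\iint|\widetilde f|^2d\omega\,dk\,.$$
The second estimate is dual to the first one with $c=1$. The limit exists because $\chi_nA\chi_n\to A$ in $\K$. \hfill$\Box$

\medskip
By (\ref{P1}) and Lemma \ref{smooth},
$$Z_1(t):=-i\int_0^te^{-i(t-t')D}P_1(t')e^{i(t-t')D}dt'$$
belongs to $C^0(I,\K)$, and its norm is at most $C\|\nabla_{t,x}\phi\|_{L^2(I\times\R^2)}$. Its density is the polarization of the vacuum, whose static value $|k|/8$ is known from the Gross-Neveu model \cite{RWP}.
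\begin{lemma}\label{resp}
For every $\chi$ we have $\rho[Z_1]=\frac18(\phi_t+{\cal B}\phi)$.
\end{lemma}
{\bf Proof:} By Lemma \ref{change}, the spatial Fourier transform of $\tr\beta(\chi_nZ_1\chi_n)(x,x)$ is
\begin{equation}\label{conv}
\frac1{8\pi^2}\int_0^t\!\!\int e^{-i\omega(t-t')}\big(I_n\widehat\phi_t(t',k)-iJ_n\widehat\phi(t',k)\big)\,d\omega\,dt'\,.
\end{equation}
Here $I_n(\omega,k)$ and $J_n(\omega,k)$ are the integrals over $S^1$ of $\frac12w_n$ and $\frac12\kappa w_n$, where $w_n=\chi(|p|/n)\chi(|q|/n)$.

The function $I_n$ is even in $\omega$, uniformly bounded, and tends to $\pi$. For $|\omega|>2|k|$ we have
$$\kappa=k\cdot\theta+O(|k|^2/|\omega|)\,,\qquad w_n=\chi(\omega/2n)^2+O(|k|/|\omega|)\,,$$
uniformly in $n$. Since $k\cdot\theta$ has mean zero, $|J_n|\le C\min(|k|,|k|^2/|\omega|)$. Furthermore
$$J_n\to J=\pi\big(\sgn\omega\,(\omega^2-|k|^2)_+^{1/2}-\omega\big)\,.$$

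Pair (\ref{conv}) with a test function. This produces factors $\int_0^\infty e^{-i\omega s}G(s,k)\,ds$, where $G$ is smooth and compactly supported in $s$, and integrable in $k$ against all polynomial weights, as are its $s$-derivatives. These factors are $O(\langle\omega\rangle^{-1})$, and their even parts are $O(\langle\omega\rangle^{-2})$. So dominated convergence applies.

The first term in (\ref{conv}) tends to $\frac18\widehat\phi_t$. The second tends to a causal convolution with Laplace symbol $(8\pi^2)^{-1}\int J(\omega)(i\lambda-\omega)^{-1}d\omega$. As a function of $z=i\lambda$, the symbol $\mu-\lambda$ is analytic in the upper half plane and is $O(1/z)$ at infinity. Its imaginary part on the real axis is $-J/\pi$. By Cauchy's formula the last integral equals $\pi^2(\mu-\lambda)$. \hfill$\Box$

\begin{lemma}\label{prod}
Let $V=\phi\beta$ and $V'=\phi'\beta$. Then
$$\|VA\|_{\K}+\|AV\|_{\K}\le C\|\phi\|_Y\|A\|_{\K}\,,\qquad \|V'[\Omega^{-1},V]\|_{\K}\le C\|\phi'\|_Y\|\phi\|_{H^1}\,.$$
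\end{lemma}
{\bf Proof:} By the fractional Leibniz rule and $\dot H^{1/2}\subset L^4$, multiplication by $\phi\in Y$ is bounded on $L^2$ and on $\dot H^{\pm1/2}$. This gives the first estimate.

The kernel of $[\Omega^{-1},V]\Omega^{1/2}$ is bounded by $C|k||\widehat\phi(k)|\,|p|^{-1}|q|^{-1/2}$. On $|p|\ge1$ we use $\|V'\|\le\|\phi'\|_{L^\infty}$ and
$$\int_{|p|\ge1}|p|^{-2}|p-k|^{-1}dp\le C\,.$$
On $|p|<1$ we use $\|V'\Omega^{-1/2}\|\le C\|\phi'\|_{L^4}$ and
$$|k|^2\int_{|p|<1}|p|^{-1}|p-k|^{-1}dp\le C\langle k\rangle^2\,.\eqno\Box$$

\noindent{\bf Proof of Prop. \ref{lin}:} The integral form of the first equation in (\ref{Zeq}) is
\begin{equation}\label{Duh}
Z(t)=e^{-itD}Z(0)e^{itD}+Z_1(t)-i\int_0^te^{-i(t-t')D}([V,Z]+P_2)e^{i(t-t')D}dt'\,.
\end{equation}
By Lemma \ref{prod} and Gronwall's inequality it has a unique solution in $C^0(I,\K)$, which depends on $(\phi,Z(0))$ in the stated way.

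The operator (\ref{Z}) satisfies (\ref{Duh}) when tested against functions with Fourier transform in $C_0^\infty(\R^2\setminus0)$. Both solutions are bounded from $L^2\cap\dot H^{-1/2}$ to $L^2$, and Gronwall's inequality gives uniqueness in this class too. So they coincide. The equation for $N$ is treated in the same way.

Now (\ref{split}) and the bound for $\rho'$ follow from Lemmas \ref{smooth}, \ref{resp}, \ref{prod} and Minkowski's inequality. The same bounds apply to differences. \hfill$\Box$

\medskip
\noindent{\bf Proof of Prop. \ref{en}:} Extend $\phi$ backward so that it vanishes near some earlier time, and start the evolution there. By Proposition \ref{lin} we may then assume that $\phi$ is smooth and compactly supported.

Replace $V$ by $V_n=\chi_nV\chi_n$ in (\ref{D}) and (\ref{Z}), and keep the initial state. Then (\ref{Zeq}) holds with $V_n$, and $Z_1$ is replaced by $\chi_nZ_1\chi_n$. The operators $V_n$ converge strongly on $L^2$ and on $\dot H^{\pm1/2}$. So the estimates above show that the corresponding $Z_n,N_n$ converge to $Z,N$ in $C^0(I,\K)$. With Lemma \ref{resp}, applied to $\chi^2$, we also get
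$$\re\tr\beta(\chi_nZ_n\chi_n)(x,x)\to\rho\quad\mbox{in }{\cal D}'\,.$$
It therefore suffices to show $\frac d{dt}E_F=\re\Tr(\partial_tV_n\,Z_n)$ for the regularized flow. We omit the index $n$.

The operator $V$ is now of trace class, even after multiplication by positive powers of $\Omega$. Let $Q_{++},Q_{--}$ be the diagonal blocks of $Q$ with respect to the sign of $D$. Then $Q^2+N^2=Q_{++}-Q_{--}$, so
$$E_F=\Tr\Omega^{1/2}(Q_{++}-Q_{--})\Omega^{1/2}+\Tr VQ+\tfrac14\Tr V\Omega^{-1}V\,.$$
By Duhamel's formula for $\gamma$, the derivative of the first term is $-i\Tr([D,V]\gamma)$. The derivative of the second is $\Tr V_tQ+i\Tr([D,V]\gamma)$. The derivative of the third is $\frac12\re\Tr V_tV\Omega^{-1}$. Their sum is $\re\Tr V_tZ$. \hfill$\Box$

\section{A quantum energy inequality on hyperboloids}
We first treat smooth fields. Call $(\gamma,\phi)$ {\it regular} if $\phi$ is smooth, is supported in ${\cal C}$ and vanishes for $t\le t_*$, and $\gamma$ is a state solving (\ref{D}) such that $Q(t_*)$ has a smooth kernel.

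Write $X=(t,x)$ and $X'=(t',x')$, and let $\Gamma(X,X')$ be the kernel of
$$U(t,t_*)\big(\gamma(t_*)-\tfrac12\big)U(t',t_*)^*\,.$$
With ${\cal D}=i\partial_t-H$ we have ${\cal D}\Gamma=0$ in $X$, and $\Gamma{\cal D}^*=0$ in $X'$. Put
$$\sigma=|x-x'|^2-(t-t')^2\,,\qquad G_+=\sigma_+^{-1/2}\,,\qquad G_-=\sgn(t-t')\,\sigma_-^{-1/2}\,.$$
The functions $G_+$ and $G_-$ are $2\pi$ times the kernels of $\Omega^{-1}\cos(t-t')\Omega$ and $\Omega^{-1}\sin(t-t')\Omega$. For the vacuum, $\Gamma=-\frac1{4\pi}(i\partial_t+D)G_+$.

The following lemma says that $\Gamma$ has Hadamard form. This is standard (cf. \cite{SV}, \cite{Za}), and we include the argument for our case.
\begin{lemma}\label{Had}
For a regular pair there are smooth matrix functions $W$ and ${\cal R}$ with
$$\Gamma=-\tfrac1{4\pi}(i\partial_t+H)(WG_+)+{\cal R}\,.$$
\end{lemma}
{\bf Proof:} The contribution of $Q(t_*)$ is smooth, so let $Q(t_*)=0$. Since $D$ and $\beta$ anticommute, ${\cal D}(i\partial_t+H)=-(\partial_t^2-\Delta+{\cal V})$ with a smooth matrix ${\cal V}$. Put $u_0=1$, and solve Hadamard's transport equations
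$$2(2j-1)\big(j+(X-X')\cdot\partial_X\big)u_j=(\partial_t^2-\Delta+{\cal V})u_{j-1}$$
by integration along segments. Let $W$ be a Borel sum of $\sum u_j\sigma^j$, and put $\Gamma_\pm=(i\partial_t+H)(WG_\pm)$. Then ${\cal D}\Gamma_\pm$ is smooth, and $W=1$ for $t,t'<t_*$.

At $t=t'$ we have $\Gamma_-=2\pi i\,\delta(x-x')$. So $\Gamma_-/2\pi i$ differs from the kernel of $U(t,t')$ by a smooth function, and $\Gamma_-{\cal D}^*$ is smooth. Off the diagonal, $\Gamma_\pm{\cal D}^*=A\sigma^{-2}G_\pm$ with the same smooth $A$ for both signs. Thus $A$ vanishes to infinite order on the light cone, and $\Gamma_+{\cal D}^*$ is smooth off the diagonal. It solves the Dirac equation in $X$ with a smooth source, so it is smooth everywhere.

Hence $\Gamma+\Gamma_+/4\pi$ solves both Dirac equations with smooth sources. It vanishes for $t,t'<t_*$, so it is smooth. \hfill$\Box$

\medskip
For timelike separated points ${\cal R}=\Gamma$. Therefore ${\cal R}$ satisfies both Dirac equations, and ${\cal R}(X,X')^*={\cal R}(X',X)$, to infinite order on the diagonal. Where the pair coincides with the vacuum, ${\cal R}$ vanishes to infinite order on the diagonal.

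Call a kernel on a surface {\it odd} if it is smooth off the diagonal and, in normal coordinates $v$ centred at the first point $y$, is a finite sum of terms $c(y,v)\,\partial_v^a|v|^{-1}$ with smooth $c$. Odd kernels define classical pseudodifferential operators. We will use that they contribute no constant term to a symmetric regularization, as in the theory of the canonical trace \cite{KV}.

Put $\alpha^0=1$ and define
$$J^\nu(X)=\re\tr\big(i\alpha^\nu S_X{\cal R}\big)(X,X)\,.$$
\begin{lemma}\label{cur}
For a regular pair, $\rho(X)=\re\tr\beta{\cal R}(X,X)$ and $\partial_\nu J^\nu=(S\phi+\phi)\rho$.
\end{lemma}
{\bf Proof:} The kernel of $Z=\gamma-\frac12+\frac12H\Omega^{-1}$ is ${\cal R}|_{t=t'}$ plus an odd kernel. Take $\chi_n$ with a compactly supported convolution kernel, and expand the coefficients $c$ in Taylor series. By scaling and parity, the odd kernel contributes to (\ref{rho}) only positive odd powers of $n$ and a term $o(1)$. The limit exists, so these powers cancel. This proves the first formula.

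For a solution $\psi$ of the Dirac equation, $\alpha^\nu\partial_\nu S\psi=-i(S+1)(V\psi)$. Hence
$$\partial_\nu(i\psi^*\alpha^\nu S\psi)=\psi^*(SV+V)\psi\,,$$
where $SV$ is the derivative of $V$. This bilinear computation applies equally to ${\cal R}$ on the diagonal. \hfill$\Box$

\medskip
Let ${\cal J}(\tau)$ be the flux of $J$ through $\Hy_\tau$.
\begin{prop}\label{QEI}
Let $(\gamma,\phi)$ be regular. Suppose that for some $t_1\in[t_*,\tau]$ the state $\gamma(t_1)$ is the vacuum outside a compact subset of $\{|x|<t_1-L\}$. Then, with an absolute constant $C$,
$${\cal J}(\tau)\ge-C\Big(\frac\tau L+\|\phi\|_{L^2(\Hy_\tau)}^2\Big)\,.$$
\end{prop}
{\bf Proof:} {\bf Step 1: passage to the hyperbolic plane.} Write the points inside the forward light cone as $e^sy$ with $y\in\Hy_1$. Then $S=\partial_s$. Let $d$ be the distance on $\Hy_1$. By conformal covariance, the substitution
$$\widetilde\psi(s,y)=e^s(y^0-\alpha^1y^1-\alpha^2y^2)^{1/2}\psi(e^sy)$$
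turns the Dirac equation into
$$i\partial_s\widetilde\psi=H_h\widetilde\psi\,,\qquad H_h=D_h+\varphi\beta\,,\qquad\varphi=e^s\phi\,.$$
Here $D_h$ is the Dirac operator of $\Hy_1$. It is essentially self-adjoint and anticommutes with $\beta$. The flux of charge becomes the norm of $L^2(\Hy_1)$. Transforming ${\cal R}$ in both variables, we have at $s=\log\tau$
$$\|\varphi\|_{L^2(\Hy_1)}=\|\phi\|_{L^2(\Hy_\tau)}\,,\qquad{\cal J}(\tau)=\int_{\Hy_1}\re\tr(H_h\widetilde{\cal R})(y,y)\,dy\,.$$

Let $\Sigma=\Sigma(s)$ be the operator on $L^2(\Hy_1)$ with kernel $-2\widetilde\Gamma|_{s=s'}$. Solving the Dirac equation backward embeds $L^2(\Hy_1)$ isometrically into $L^2(\R^2)$, and $\Sigma$ is the compression of $1-2\gamma$. So $-1\le\Sigma\le1$. The corresponding operator $\Sigma_0$ of the vacuum is invariant under isometries and does not depend on $s$.

Let $B$ be the ball of radius $\log(\tau/L)$ that corresponds to $\Hy_\tau\cap\overline{\cal C}$. At $s=\log\tau$ the function $\varphi$ is supported in $B$, and $1_{B^c}(\Sigma-\Sigma_0)1_{B^c}=0$. If $B_j$ is the $j$-neighbourhood of $B$, then $|B_4|\le C\tau/L$.

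\smallskip\noindent
{\bf Step 2: the symbol of $\Sigma$.} We have $\sigma=2e^{s+s'}(\cosh d-\cosh(s-s'))$. The distribution $(\cosh d-\cosh(s-s'))_+^{-1/2}$ is even in $s-s'$, and it is annihilated by $\partial_s^2-\Delta_{\Hy_1}-\frac14$. So at $s=s'$ each of its derivatives is a tangential derivative of $(\cosh d-1)^{-1/2}$. By Lemma \ref{Had}, the kernel of $\Sigma$ is $-2\widetilde{\cal R}$ plus an odd kernel.

Let $\Psi^j$ denote the classical pseudodifferential operators of order $j$, and put $\Lambda=(1+D_h^2)^{1/2}$. Then $\Sigma\in\Psi^0$, and its principal symbol is that of $D_h\Lambda^{-1}$, as for the vacuum.

The complete symbol of $\Sigma$ has square one. Indeed, $Q(t_*)$ does not affect the symbol. If $Q(t_*)=0$, extend a compact part of the hyperboloid to a Cauchy surface that is flat at infinity. On this surface $1-2\gamma$ is a pseudolocal involution.

Now $(H_h\Lambda^{-1})^2-1\in\Psi^{-2}$ and $[H_h,H_h\Lambda^{-1}]\in\Psi^{-1}$. Consider the symbol of order $-1$ of $\Sigma-H_h\Lambda^{-1}$. By the previous paragraph it anticommutes with the principal symbol of $D_h$. By $i\partial_s\Sigma=[H_h,\Sigma]$ it also commutes with it. So it vanishes, and
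\begin{equation}\label{sym}
\Sigma-\Lambda^{-1}H_h\in\Psi^{-2}\,.
\end{equation}

\smallskip\noindent
{\bf Step 3: completing the square.} Choose even real functions with Fourier transforms supported in $[-1,1]$ that differ from $\langle\lambda\rangle^{1/2}$ and $\langle\lambda\rangle^{-1/2}$ by Schwartz functions. Let $a$ and $b$ be these functions of $D_h$. By finite speed of propagation their kernels are supported in $d\le1$. Also $ab=1+r$, where $r$ is a Schwartz function of $D_h$ with kernel supported in $d\le2$. Define
\begin{eqnarray*}
{\cal E}&=&bH_h^2b+a^2-bH_h\Sigma a-a\Sigma H_hb\\
&=&(bH_h-a\Sigma)(bH_h-a\Sigma)^*+a(1-\Sigma^2)a\;\ge\;0\,.
\end{eqnarray*}
By Step 2, ${\cal E}\in\Psi^{-3}$. So its kernel is continuous, and $\nu(y)=\tr{\cal E}(y,y)\ge0$.

Let ${\cal E}_0$ be the same operator for the vacuum. It gives an absolute constant $\nu_0$, and $\nu=\nu_0$ outside $B_1$. Hence
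\begin{equation}\label{low}
\int(\nu-\nu_0)\,dy\ge-\nu_0|B_1|\,.
\end{equation}

\smallskip\noindent
{\bf Step 4: evaluation of the integral.} Multiply the kernels of $\Sigma$ and $\Sigma_0$ by a cutoff in $d$ that equals one for $d\le3$. This does not change $\nu$ or $\nu_0$. Now $A=H_h\Sigma-D_h\Sigma_0$ has a compactly supported kernel, and so has
$${\cal E}-{\cal E}_0=b(H_h^2-D_h^2)b-bAa-aA^*b\in\Psi^{-3}\,.$$
Thus ${\cal E}-{\cal E}_0$ is of trace class, and its trace is the integral in (\ref{low}).

In $H_h^2-D_h^2=\varphi^2+[D_h,\varphi]\beta$ the last term anticommutes with $\beta$. So it has zero trace against even functions of $D_h$. By cyclicity and homogeneity,
\begin{equation}\label{heat}
\Tr e^{-\varepsilon D_h^2}({\cal E}-{\cal E}_0)=c(\varepsilon)\|\varphi\|_{L^2}^2-2\re\Tr\big(e^{-\varepsilon D_h^2}(1+r)A\big)\,,
\end{equation}
where the function $c(\varepsilon)$ does not depend on $(\gamma,\phi)$.

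The kernel of $A$ is $-2H_h\widetilde{\cal R}$ plus an odd kernel. In normal coordinates the heat kernel has an expansion $\varepsilon^{-1}e^{-|v|^2/4\varepsilon}\sum\varepsilon^jh_j(y,v)$ with smooth $h_j$. For multi-indices $k,l$, the pairing of $\partial_v^k|v|^{-1}$ with $v^le^{-|v|^2/4\varepsilon}$ is a multiple of $\varepsilon^{(1+|l|-|k|)/2}$, and it vanishes unless $|l|-|k|$ is even. Therefore
$$\re\Tr(e^{-\varepsilon D_h^2}A)=\sum_{j\ge0}c_j\varepsilon^{-j-1/2}-2{\cal J}(\tau)+o(1)$$
with a finite sum.

The left hand side of (\ref{heat}) converges as $\varepsilon\to0$. Taking any pair with $\varphi\neq0$, we see that $c(\varepsilon)$ has an expansion of the same form. Its constant term $c^*$ is an absolute constant. Comparison of the constant terms in (\ref{heat}) gives
\begin{equation}\label{ident}
\int(\nu-\nu_0)\,dy=c^*\|\varphi\|_{L^2}^2+4{\cal J}(\tau)-2\re\Tr(rA)\,.
\end{equation}

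The cutoff in $d$ does not affect $\Tr(rA)$, so we may use $\|\Sigma\|,\|\Sigma_0\|\le1$. The diagonal of $rA$ vanishes outside $B_2$. Hence $|\Tr(rA)|$ is at most twice the sum of the trace norms of
$$1_{B_2}rD_h=(1_{B_2}rD_h\Lambda^2)(\Lambda^{-2}1_{B_4})\quad\mbox{and}\quad1_{B_2}r\varphi=(1_{B_2}r\Lambda^2)(\Lambda^{-2}\varphi)\,.$$
Each factor is a Hilbert-Schmidt operator. By homogeneity its norm is at most $C|B_4|^{1/2}$, except for the last factor, whose norm is $C\|\varphi\|_{L^2}$. Thus
$$|\Tr(rA)|\le C(|B_4|+\|\varphi\|_{L^2}^2)\,.$$
Together with (\ref{low}) and (\ref{ident}), this proves the proposition. \hfill$\Box$

\medskip
\noindent{\bf Proof of Prop. \ref{work}:} By Proposition \ref{lin} and the trace theorem, all terms are continuous in $\phi\in\X$ and in $Q(t_*)\in\K$. So we may assume that $\phi$ is smooth.

\smallskip\noindent
{\bf Proof of (\ref{W1}).} Replace $\phi$ by the Lipschitz function
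$$\phi\big(\min(t,\sqrt{\tau^2+|x|^2}),x\big)\,.$$
By causality this does not change $\rho$ in ${\cal G}_\tau$. Its time derivative vanishes outside ${\cal G}_\tau$. Now apply Proposition \ref{en} and use $E_F\ge0$ at a late time.

\smallskip\noindent
{\bf Proof of (\ref{W2}).} Let $\chi_n$ be the convolution with a radial probability density in $C_0^\infty(\{|x|<1/n\})$. Replace $\gamma(t_*)$ by
$$\chi_n\gamma(t_*)\chi_n+(1-\chi_n^2)\gamma_0=\gamma_0+Q_n\,,\qquad Q_n=\chi_nQ(t_*)\chi_n\,.$$
This is a state, and it is the vacuum outside a compact subset of $\{|x|<R_*\}$. The kernel of $Q_n$ is smooth, and $Q_n\to Q(t_*)$ in $\K$. So the new pair is regular.

The flux of $J$ through $t=t_*$ is
$${\cal J}_*=t_*\Tr(DQ_n)+d_n\,,\qquad d_n=\int\re\tr(ix\cdot\nabla Q_n)(x,x)\,dx\,.$$
Because $Q(t_*)$ is localized, $DQ_n$ is of trace class, and
$$\Tr(DQ_n)=\Tr\chi_n^2\Omega(Q_{++}-Q_{--})\le E_*\,.$$
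To bound $d_n$, consider the free evolution of the state $\gamma_0-\beta Q_n\beta=1-\beta(\gamma_0+Q_n)\beta$. It has the same value of $\Tr(DQ)$, while $d_n$ changes sign. Apply Proposition \ref{QEI} to it with $\phi=0$, $L=1$, and initial time and $\tau$ both equal to $R_*+1$. Since $J$ is then conserved, we get
$$(R_*+1)E_*-d_n\ge-C(R_*+1)\,.$$
Thus ${\cal J}_*\le C_*L$, uniformly in $n$. By Lemma \ref{cur}, the integral in (\ref{W2}) equals ${\cal J}(\tau)-{\cal J}_*$. Proposition \ref{QEI} now gives (\ref{W2}).

\smallskip\noindent
{\bf Proof of (\ref{W3}).} We keep the regularized state. Let $\phi^\sharp=\phi$ for $t\le T$, and
$$\phi^\sharp(t,x)=\frac Tt\,\phi\Big(T,\frac Ttx\Big)\qquad\mbox{for }t\ge T\,.$$
This field is Lipschitz and supported in ${\cal C}$, and $S\phi^\sharp+\phi^\sharp=0$ for $t>T$. Moreover
$$\|\phi^\sharp\|_{L^2(\Hy_T)}^2=\int\phi(T,x)^2\frac{T\,dx}{\sqrt{T^2-|x|^2}}\le\Big(\frac TL\Big)^{1/2}\|\phi(T)\|_{L^2}^2\,.$$

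Approximate $\phi^\sharp$ in $\X$ by smooth fields supported in ${\cal C}$. For each of them, replace the state $\gamma(T)$ by $w\gamma(T)w^*$ and continue the evolution. The replacement adds a smooth kernel, so the new pair is regular. It satisfies the hypothesis of Proposition \ref{QEI} with $t_1=\tau=T$. The flux of $J$ through $t=T$ increases by $\Theta_w$. Lemma \ref{cur} and Proposition \ref{QEI} give
$${\cal J}_*+\int_{t<T}(S\phi+\phi)\rho+\Theta_w+\int_{{\cal G}_T\cap\{t>T\}}(S\phi+\phi)\rho^w\ge-C\Big(\frac TL+\|\phi\|_{L^2(\Hy_T)}^2\Big)\,,$$
where $\rho^w$ is the density of the new state.

For $u\in C_0^\infty$ the functions $\gamma(T)u=Z^*u+\frac12u-\frac12\Omega^{-1}Hu$ stay bounded in $H^{1/2}$ along the approximation. So $w\gamma(T)w^*-\gamma(T)$ stays bounded in $\K$, and $\rho^w$ stays bounded in $L^2$ on bounded time intervals, by Proposition \ref{lin}. The last integral on the left therefore tends to zero. In the limit we obtain (\ref{W3}). \hfill$\Box$

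\end{document}
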